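# Volatility functionals from noisy prices on a fixed tick grid

Claude

*Autonomous unpublished manuscript*

We study prices that are perturbed by i.i.d. multiplicative noise of unknown distribution and then rounded to a fixed tick size. The usual noise-robust volatility estimators are inconsistent in this model. We show that the integrated volatility can nevertheless be estimated consistently whenever the support of the noise contains a right half-line. For smooth noise distributions we construct estimators of general volatility functionals that converge stably at the optimal rate $n^{-1/4}$, also under infinite activity jumps. The result depends on the arithmetic of the grid. If the noise is additive on the scale on which the grid is equidistant, no consistent estimator exists. In that case we show that the unavoidable error is of the order of the squared tick size, and we give an estimator whose limiting error has this order and a pivotal law.

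## 1. Introduction

The log-price of a liquid asset is usually described by an Itô semimartingale

$$X_t=X_0+\int_0^t a_u\,du+\int_0^t\sigma_u\,dW_u+J_t,\tag{1.1}$$

where $W$ is a Brownian motion and $J$ is a jump process. With $c=\sigma^2$, the objects of interest are the functionals

$$V(g)=\int_0^1 g(c_t)\,dt .$$

They include the integrated volatility $IV=\int_0^1c_t\,dt$, the integrated quarticity and all other integrated powers of $\sigma$.

At high frequencies $X$ is observed with microstructure noise, and for additive noise the theory is well developed. The two scales estimator of Zhang, Mykland and Aït-Sahalia [24] is consistent for $IV$. The estimators of Zhang [23] and of Barndorff-Nielsen, Hansen, Lunde and Shephard [1] attain the optimal rate $n^{-1/4}$ found by Gloter and Jacod [5], and Reiss [19] obtained the efficient variance. Podolskij and Vetter [17] used local averages to reach other powers of volatility and to allow for jumps. Their idea led to the pre-averaging method of Jacod, Li, Mykland, Podolskij and Vetter [7], which was extended by Jacod, Podolskij and Vetter [8] and, to general smooth $g$, by Chen [2].

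However, transaction prices are multiples of a tick size $\alpha$. The natural way to include this is the model of Li and Mykland [12], in which the noisy price is rounded:

$$S_i=\alpha\Big\lfloor \frac{\exp(X_{i/n}+U_i)}{\alpha}+\frac12\Big\rfloor,\qquad i=1,\dots,n.\tag{1.2}$$

The observation error is then no longer centred given $X$. Let $\mu(x)$ be the conditional mean of the observed log-price. It is shown in [12] that the two scales estimator converges to $\int_0^1\mu'(X_t)^2c_t\,dt$, a quantity that can be arbitrarily much larger than $IV$ when the noise is small. Pre-averaging has the same limit, so it covers rounding only for special noise laws (see [7]). Delattre and Jacod [4], Rosenbaum [21], Li and Mykland [13] and Li, Zhang and Li [14] work with a tick size that tends to zero. Dahlhaus and Neddermeyer [3] use particle filters for specified noise mechanisms. Without noise and with fixed $\alpha$, the integrated volatility cannot be recovered (see [21]). To our knowledge it has remained open whether $IV$ can be estimated consistently in (1.2) when $\alpha$ is fixed and the law of $U$ is unknown.

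In this paper we show that it can, and that rounding does not even affect the rate. Our main result, Theorem 5, is a feasible stable central limit theorem at rate $n^{-1/4}$ for every smooth functional $V(g)$. It allows for leverage and for jumps in price and volatility, and it needs no moments of the noise.

The reason is that the rounding thresholds are not equidistant on the logarithmic scale. Comparing neighbouring thresholds gives linear functional equations for the quantile function of the noise. These equations determine it because the gaps between thresholds are incommensurable. They determine it stably because the ratios of the gaps are not well approximable by rationals. Some such property is necessary: on an equidistant grid $IV$ is not identified. We show that it can then be recovered up to an error of order $\alpha^2$, and no better.

Section 2 contains the assumptions and the estimators, and Section 3 the asymptotic theory for model (1.2). Equidistant grids are treated in Section 4, and Section 5 discusses limitations and open questions. All proofs are in the Appendix.

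## 2. Basic notations and definitions

The process $X$ is defined on $(\Omega,\mathcal F,(\mathcal F_t)_{t\in[0,1]},P)$. We take $J_t=\sum_{u\le t}\Delta X_u$ and write $dt\,\Pi_t(dx)$ for the compensator of the jump measure. The $U_i$ are i.i.d. and independent of $\mathcal F_1$, with unknown distribution function $F$. Stable convergence is understood with respect to $\mathcal F_1$. Of the following conditions, (H) is assumed throughout.

**(H):** The processes $a_t$ and $\int(|x|^r\wedge1)\Pi_t(dx)$ are predictable and locally bounded for some $r\in[0,1)$. The process $\sigma$ is adapted and càdlàg, with $\sigma_t>0$ and $\sigma_{t-}>0$.

**(V):** $c$ is an Itô semimartingale, possibly with jumps, whose characteristics have locally bounded densities.

**(N$_s$):** $F\in C^s(\mathbb R)$ for an integer $s\ge5$, the first three derivatives of $F$ are bounded, and $F'>0$ on $\{0<F<1\}$.

Under (N$_s$) the quantile function $q=F^{-1}$ is $C^s$ on $(0,1)$. Normal, logistic and Student distributions satisfy (N$_s$) for every $s$.

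For integers $l\ge0$ define the thresholds and their gaps by

$$x_l=\log\big(\alpha(l+\tfrac12)\big),\qquad\theta_l=x_{l+1}-x_l .$$

We use the data through the indicators

$$B_i(l)=1_{\{S_i\le\alpha l\}}=1_{\{X_{i/n}+U_i<x_l\}} .$$

Given $X$, these are unbiased observations at time $i/n$ of the semimartingale

$$Z_t(l)=F(x_l-X_t).$$

Fix $\kappa>0$ and set

$$K=\lfloor\kappa\sqrt n\rfloor,\quad h=\frac{2K}n,\quad M=\lfloor1/h\rfloor,\quad t_m=mh,\quad\nu=\frac{2K^2+1}{3Kn},\quad v_n=n^{-1/4}\log n .$$

Block $m\in\{1,\dots,M\}$ consists of the $2K$ observations in $(t_{m-1},t_m]$. Let $\hat p_m(l)$ be the mean of $B_i(l)$ over block $m$. For any sequence or process $Y$, let $\bar Y_m$ be its mean over the second half of the block minus its mean over the first half. This is the averaged increment of [17].

We first estimate $q$. Whenever both arguments lie in $(0,1)$,

$$q(Z_t(l+1))-q(Z_t(l))=\theta_l .\tag{2.1}$$

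The unknown $X_t$ has dropped out, and the equation is linear in $q$. Choose a *window* $I=[p_1,p_2]\subset(0,1)$ with midpoint $p_*$. Let $\mathcal S$ be the space of $f\in H^s(I)$ with $f(p_1)=0$, normed by $\|f\|^2=\sum_{j=1}^s\int_I(f^{(j)})^2$. Each $f\in\mathcal S$ is extended to $[0,1]$ by its tangents at $p_1$ and $p_2$. Put

$$D_{m,l}(f)=f(\hat p_m(l+1))-f(\hat p_m(l)),\qquad\mathcal A=\{(m,l):m\ge2,\ \hat p_{m-1}(l),\hat p_{m-1}(l+1)\in I\}.$$

Our estimator of $q-q(p_1)$ is the smoothing spline

$$\hat q=\mathop{\rm argmin}_{f\in\mathcal S}\Big\{h\sum_{(m,l)\in\mathcal A}(D_{m,l}(f)-\theta_l)^2+\lambda\|f\|^2\Big\},\qquad\lambda=n^{-3/4}.\tag{2.2}$$

Next, $c_t$ equals $q'(Z_t(l))^2$ times the squared volatility of $Z(l)$. For $m\ge3$ let $\ell_m$ be the smallest $l$ minimising $|\hat p_{m-2}(l)-p_*|$, and set

$$\zeta_m=\frac{\hat q'(\hat p_{m-1}(\ell_m))^2}{\nu}\Big(\bar B_m(\ell_m)^2\wedge v_n^2-\frac2K\hat p_m(\ell_m)\big(1-\hat p_m(\ell_m)\big)\Big).\tag{2.3}$$

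The truncation removes jumps, in the spirit of Mancini [15]. Split $\zeta_3,\dots,\zeta_M$ into consecutive groups of size $L=\lfloor n^{1/5}\rfloor$, discarding an incomplete last group. Let $\hat c_j$ and $\hat s_j=L^{-1}\sum(\zeta_m-\hat c_j)^2$ be the empirical mean and variance of group $j$. For $g\in C^3((0,\infty))$ define

$$V_n(g)=Lh\sum_j\Big(g(\hat c_j)-\frac{g''(\hat c_j)\hat s_j}{2L}\Big),\qquad\Sigma_n(g)=\sqrt n\,Lh^2\sum_jg'(\hat c_j)^2\hat s_j,\tag{2.4}$$

omitting terms with $\hat c_j\le0$. The bias correction follows Jacod and Rosenbaum [10] and Chen [2].

## 3. Asymptotic theory

### 3.1. Consistency

Identification of $IV$ needs no smoothness. If $Z_t(l)>Z_u(l')$, then $X_t-X_u<x_l-x_{l'}$, and the differences $x_l-x_{l'}$ are dense in $\mathbb R$. With $m(t)=(\lceil t/h\rceil\vee1)\wedge M$, this suggests the following upper bound for $X_t-X_u$:

$$\Gamma_n(t,u)=2v_n+\inf\{x_l-x_{l'}:\hat p_{m(t)}(l)>\hat p_{m(u)}(l')+2v_n\}.$$

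Let $\hat N$ be the largest power of two $N\le\log n$ such that

$$\Gamma_n\big(\tfrac iN,\tfrac{i-1}N\big)+\Gamma_n\big(\tfrac{i-1}N,\tfrac iN\big)\le\frac1N,\qquad i=1,\dots,N,\tag{3.1}$$

with $\hat N=1$ if there is none.

**Theorem 1.** *If $F$ is strictly increasing on some half-line $[y_0,\infty)$, then*

$$\sum_{i=1}^{\hat N}\Big(\Gamma_n\big(i/\hat N,(i-1)/\hat N\big)^2\wedge\hat N^{-2/3}\Big)\xrightarrow{P}IV .$$

### 3.2. Estimation of the noise distribution

A rate requires a quantitative form of incommensurability. For an integer $k\ge2$ and $\gamma>0$, consider the property

$$\inf_{j\in\mathbb N}\ j^{\gamma}\max_{0\le i<k}{\rm dist}\big(j\theta_{l+i}/\theta_l,\mathbb Z\big)>0 .\tag{3.2}$$

**Proposition 2.** *For $k\ge2$ and $\gamma>2/(k-1)$ there is a computable $l_0$ such that (3.2) holds for all $l\ge l_0$. For $k=2$ and $\gamma=5$ one can take $l_0=510$.*

From now on we fix $k$, $\gamma$ and $l_0\ge1$ as in Proposition 2, with

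$$\gamma<(2s-9)/4.\tag{3.3}$$

This is possible for every $s\ge5$, by taking $k=10$. For $s=15$ we may take $k=2$ and $l_0=510$.

Write $I_\varepsilon=[p_1+\varepsilon,p_2-\varepsilon]$. For $l\ge l_0$ and $0<\varepsilon<(p_2-p_1)/2$, let $\Omega(I,l,\varepsilon)$ be the event on which the following hold.

- **(A)** For every $t\in[0,1)$ there is an $l'$ with $Z_t(l'),Z_t(l'+1)\in I_\varepsilon$.
- **(B)** For $l-1\le l'\le l+k-1$, the occupation measure $\int_0^11_{\{Z_t(l')\in\cdot\}}dt$ has a density of at least $\varepsilon$ almost everywhere on $I$.

Let $\Omega(I)$ be the union of these events over $l$ and $\varepsilon$.

**Remark 1.** Condition (A) holds for some $\varepsilon$ if the interval $q(I)$ is more than two ticks wide at all prices that occur. Condition (B) asks that the price moves. Suppose that $X$ is continuous, so that its local time is positive inside its range, and take $s=15$, $k=2$. For prices above 510 ticks, (B) then holds for some $l$ and $\varepsilon$ once the range of $X$ exceeds the length of $q(I)$ by more than three ticks. Neither condition involves the tails of the noise, which may have bounded support.

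**Theorem 3.** *Assume* (N$_s$)*. There is an $\varepsilon_0>0$ such that, in restriction to $\Omega(I)$,*

$$\sup_{p\in I}|\hat q'(p)-q'(p)|=O_p(n^{-1/4-\varepsilon_0}).$$

Thus the noise distribution is learned faster than the volatility, although $X$ is never observed.

### 3.3. Central limit theorems

Let $z_t$ be the value among the $Z_t(l)$ that is nearest to $p_*$, and set

$$\omega_t^2=z_t(1-z_t)q'(z_t)^2,\qquad\Sigma(g)=4\kappa\int_0^1g'(c_t)^2\Big(c_t+\frac{3\omega_t^2}{\kappa^2}\Big)^2dt .$$

**Theorem 4.** *Assume* (V) *and* (N$_s$)*, and let $g\in C^3((0,\infty))$. In restriction to $\Omega(I)$,*

$$n^{1/4}\big(V_n(g)-V(g)\big)\xrightarrow{\mathcal D_{st}}\sqrt{\Sigma(g)}\,\mathcal N,\qquad\Sigma_n(g)\xrightarrow{P}\Sigma(g),\tag{3.4}$$

*where $\mathcal N$ is standard normal and independent of $\mathcal F_1$.*

The limit is the same as with the true $q'$ in (2.3). For $g(c)=c$ it is the limit in Corollary 1 of [17], with their constants equal to $\kappa$ and $2$ and with $\omega_t^2$ in place of the noise variance.

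A data-driven window removes the restriction to $\Omega(I)$. Enumerate all triples $(I,l,\varepsilon)$ with rational $p_1,p_2,\varepsilon$. Put $b_n=1/\log n$ and $k_n(z)=b_n^{-1}(1-|z|/b_n)_+$. We *accept* a triple if

$$h\sum_m\min_{l'}\big\{{\rm dist}(\hat p_m(l'),I_\varepsilon)+{\rm dist}(\hat p_m(l'+1),I_\varepsilon)\big\}\le b_n\tag{3.5}$$

and

$$h\sum_mk_n(\hat p_m(l')-z)\ge\varepsilon-b_n\quad\text{for all }z\in I_{b_n},\ l-1\le l'\le l+k-1 .\tag{3.6}$$

Let $\hat I$ be the window of the first accepted triple among the first $n$, or an arbitrary fixed window if none is accepted.

**Theorem 5.** *Assume* (V) *and* (N$_s$) *with some $s\ge5$, and suppose that $F(y)<1$ for all $y$. Then $P(\hat I=I_*)\to1$ for an $\mathcal F_1$-measurable window $I_*$. For every $g\in C^3((0,\infty))$, the estimators computed with $\hat I$ satisfy (3.4) on all of $\Omega$, where $\Sigma(g)$ is computed with $I_*$. In particular, if $\int_0^1g'(c_t)^2dt>0$ almost surely, then*

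$$\frac{n^{1/4}(V_n(g)-V(g))}{\sqrt{\Sigma_n(g)}}\xrightarrow{\mathcal D}\mathcal N(0,1).$$

The rate is optimal. The $S_i$ are functions of the unrounded observations $X_{i/n}+U_i$. For constant $\sigma$ and Gaussian noise, the latter form a locally asymptotically normal experiment with rate $n^{-1/4}$ (see [5]).

## 4. Equidistant grids

In this section $J=0$, and we observe

$$Y_i=\alpha\Big\lfloor\frac{X_{i/n}+U_i}\alpha+\frac12\Big\rfloor .\tag{4.1}$$

This model arises if log-prices are rounded, or if $X$ is the price itself and the noise is additive. Let $\Phi$ be the set of smooth functions with $\phi'>0$ and $\phi(x+\alpha)=\phi(x)+\alpha$, and put

$$IV(\phi)=\int_0^1\phi'(X_t)^2c_t\,dt,\qquad\underline{IV}=\inf_{\phi\in\Phi}IV(\phi).$$

Here $IV(\phi)$ is the integrated volatility of $\phi(X)$. Let $\hat Y_m$ and $\hat v_m$ be the empirical mean and variance of the $Y_i$ in block $m$, and define

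$$\underline{IV}_n=\inf_\psi\ \frac h\nu\sum_{m=2}^M\psi(\hat Y_{m-1})^2\Big(\bar Y_m^2-\frac{2\hat v_m}K\Big).$$

The infimum runs over all $\alpha$-periodic $\psi$ with $\int_0^\alpha\psi=\alpha$ and Lipschitz constant at most $\log n$.

**Theorem 6.** (i) *For $\phi\in\Phi$, the process $\phi(X)$ and the i.i.d. noise $U_i^\phi=\alpha/2-\phi(\alpha/2-U_i)$ generate the same observations (4.1) as $X$ and $U$. Let $0<\varepsilon<1$ and $\phi_j(x)=x+j\varepsilon\alpha\sin(2\pi x/\alpha)/(2\pi)$. For every $n$ and every estimator $T_n$, almost surely,*

$$\max_{j=-1,0,1}|T_n-IV(\phi_j)|\ge\frac{\varepsilon^2}2\int_0^1\cos^2(2\pi X_t/\alpha)c_t\,dt>0 .\tag{4.2}$$

(ii) *Assume* (V) *and $EU_1^4<\infty$. Suppose that $\mu(x)=E[Y_i\mid X_{i/n}=x]$ is $C^2$ with $\mu'>0$. Then $\underline{IV}_n\xrightarrow{P}\underline{IV}$.*

The transformation in (i) preserves (H), (V), (N$_s$) and the condition $F<1$. Adding a constant to $\phi$ recentres the noise. Hence Theorems 1 and 5 have no analogue in model (4.1). The assumptions of (ii) hold for Gaussian noise of any variance. The next result shows that $\underline{IV}$ is very close to $IV$.

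**Theorem 7.** *As $\alpha\to0$,*

$$\alpha^{-2}(IV-\underline{IV})\xrightarrow{\mathcal D_{st}}\sum_{j=1}^\infty\frac{\mathcal N_j^2+\mathcal N_j'^2}{\pi^2j^2},$$

*where the $\mathcal N_j,\mathcal N_j'$ are independent standard normal variables, independent of $\mathcal F_1$.*

The limit is distributed as four times the limit of Watson's statistic [22], and it depends neither on $\sigma$ nor on $F$. For example, $[\underline{IV}_n,\underline{IV}_n+0.75\alpha^2]$ covers $IV$ with a probability close to $0.95$ if first $n\to\infty$ and then $\alpha\to0$. In contrast, the usual estimators converge to $\int_0^1\mu'(X_t)^2c_t\,dt$. When $U/\alpha$ has a fixed law and $\mu'\not\equiv1$, their bias does not vanish as $\alpha\to0$.

**Remark 2.** The order $\alpha^2$ is optimal. Take $X=W$ and $\varepsilon=\alpha\le1/2$ in (4.2). The three processes $\phi_j(W)$ have drift bounded by $\pi$ and volatility in $[1/2,3/2]$, and the lower bound is $\alpha^2(1/4+o_p(1))$. So for any sample size, no estimator has an error $o_p(\alpha^2)$ uniformly over processes with these bounds.

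## 5. Conclusions and directions for future research

With a fixed tick size and an unknown noise law, what can be learned about volatility depends on the grid. In model (1.2) smooth functionals can be estimated at the same rate as without rounding. In model (4.1) an error of order $\alpha^2$ remains, whatever the sample size.

Our results are asymptotic, and we have not studied finite samples. When the price is large relative to the tick, the ratios $\theta_{l+1}/\theta_l$ are close to one and the constants in Theorem 3 are large. We expect Section 4 to be the better guide there unless $n$ is very large, and a theory connecting the two regimes would be useful. If the price hardly moves, Theorems 1 and 5 draw on the upper tail of the noise, whereas Theorem 4 does not. Identification also uses that the noise law is constant in time. Finally, we have not minimised the asymptotic variance, and the efficiency bound for model (1.2) is not addressed here.

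## Appendix

By localisation (see Jacod and Protter [9], Section 4.4.1) we may assume that $a$, $c$, $1/c$, the jumps of $X$ and $\int|x|^r\Pi_t(dx)$ are bounded. Under (V) we may assume the same for the characteristics of $c$. Our asymptotic assertions are invariant under an equivalent change of measure on $\mathcal F_1$, so by Girsanov's theorem we take $a=0$. Constants are denoted by $C$. We write $E_m$ for conditional expectation given $\mathcal G_m=\mathcal F_{t_m}\vee\sigma(U_i:i\le2Km)$.

We use three standard estimates. First, if $\varphi$ and its first two derivatives are bounded, Itô's formula gives

$$|E[Y_t-Y_u\mid\mathcal F_u]|+E[(Y_t-Y_u)^2\mid\mathcal F_u]\le C(t-u)\tag{A.1}$$

for $Y=\varphi(x-X)$, uniformly in $x$. Under (V) this also holds for $Y=\varphi(x-X)c$.

Second, the oscillation of $X$ over an interval of length $2h$ has second moment $O(h)$. It exceeds a fixed multiple of $v_n$ with probability $O(n^{-1/4})$, by the exponential inequality for the continuous part and Markov's inequality for $\sum|\Delta X|$.

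Third, by the Dvoretzky–Kiefer–Wolfowitz inequality, the empirical distribution function of the $U_i$ in a block is farther than $y$ from $F$ with probability at most $2e^{-4Ky^2}$.

Put $\delta_m=\sup_l\sup_{t_{m-1}\le t\le t_{m+1}\wedge1}|\hat p_m(l)-Z_t(l)|$. If $F$ is Lipschitz, the last two estimates yield

$$E\delta_m^2\le Ch,\qquad P(\delta_m>v_n)\le Cn^{-1/4}.\tag{A.2}$$

**Proof of Theorem 1.** Let $F_-(y)=P(U_1<y)$. With probability $1-O(n^{-1/4}\log n)$ we have

$$F_-(x_l-X_t-v_n)-v_n\le\hat p_{m(t)}(l)\le F_-(x_l-X_t+v_n)+v_n$$

for all $l$ and all dyadic $t$ with denominator at most $\log n$. We work on this event. By monotonicity, $\Gamma_n(t,u)\ge X_t-X_u$ at all these times.

Fix dyadic $t,u$ and $\eta>0$. Since $x_l\to\infty$ and $\theta_l\to0$, there are $l,l'$ with

$$y_0<x_{l'}-X_u<x_l-X_t<x_{l'}-X_u+\eta .$$

By strict monotonicity this pair enters the infimum for large $n$. Hence $\Gamma_n(t,u)\to X_t-X_u$ and $\hat N\to\infty$ in probability.

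Under (3.1), each $\Gamma_n(i/N,(i-1)/N)$ is within $1/N$ of the corresponding increment of $X$. The estimator is then within $2\hat N^{-1/3}$ of $T_{\hat N}$, where

$$T_N=\sum_{i=1}^N\big((X_{i/N}-X_{(i-1)/N})^2\wedge N^{-2/3}\big).$$

It remains to see that $T_N\to IV$ almost surely along powers of two. Removing the jumps changes $T_N$ by at most $2N^{-1/3}\sum|\Delta X|$. For the continuous part the truncation is eventually inactive, by Hölder continuity. Its realised volatility has mean squared error $O(1/N)$, which is summable along powers of two. □

**Proof of Proposition 2.** We use Padé integrals for logarithms, a classical device (see Rhin and Toffin [20]). Let $N=2l+1$, so that $\theta_{l+i-1}=\int_{2i-2}^{2i}dx/(N+x)$. Constants may depend on $k$ and $N$. Put $R(x)=\prod_{i=0}^k(x-2i)$ and $\overline R=\max_{[0,2k]}|R|$. Fix $\underline R>0$ smaller than the maximum of $|R|$ on each interval $[2i-2,2i]$.

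We first bound the linear form $\mathcal L=\sum_{i=1}^kb_i\theta_{l+i-1}$ from below, for integers $b_i$ with $H=\max|b_i|\ge1$. Choose $R_0$, equal to $\pm1$ times a product of some of the factors $x-2,\dots,x-2(k-1)$, such that $b_iR_0\ge0$ on $[2i-2,2i]$ for each $i$. For even $p$ set

$$\mathcal I_p=\sum_{i=1}^kb_i\int_{2i-2}^{2i}\frac{R_0(x)R(x)^p}{(N+x)^{p+1}}\,dx .$$

No summand is negative, so

$$C^{-1}H\big(\underline R/(N+2k)\big)^p\le\mathcal I_p\le CH(\overline R/N)^p .\tag{A.3}$$

Write $R_0R^p=\sum_j\beta_jy^j$ with $y=N+x$ and $\beta_j\in\mathbb Z$. Termwise integration shows that $\mathcal I_p-\beta_p\mathcal L$ is an integer combination of the numbers $\beta_jy_i^{j-p}/(j-p)$, where $j\ne p$ and $y_i=N+2i$. Since $(y-y_i)^p$ divides the polynomial in $\mathbb Z[y]$, the number $\beta_jy_i^{j-p}$ is an integer also for $j<p$. Hence

$$d_p(\mathcal I_p-\beta_p\mathcal L)\in\mathbb Z,\qquad d_p={\rm lcm}(1,\dots,kp+k)\le3^{kp+k},$$

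where the inequality is due to Hanson [6].

Suppose $N>3^k\overline R$. By (A.3) there is an even $p\le C+\log H/\log(N/(3^k\overline R))$ with $0<d_p\mathcal I_p\le1/2$. A number congruent modulo one to $x\in(0,1/2]$ has modulus at least $x$. Therefore $|\beta_p\mathcal L|\ge\mathcal I_p$. Cauchy's estimate on $|y|=(N+2k)/k$ gives $|\beta_p|\le C\big(k(1+1/k)^{k+1}(N+2k)^k\big)^p$. Together with (A.3),

$$|\mathcal L|\ge C^{-1}H^{1-\tau},\qquad\tau=\frac{\log\big(k(1+1/k)^{k+1}(N+2k)^{k+1}/\underline R\big)}{\log\big(N/(3^k\overline R)\big)} .$$

Now fix $j\ge1$. Let $n_i\in[0,j]$ be an integer nearest to $j\theta_{l+i-1}/\theta_l$, and let $\eta$ be the largest of the $k$ distances. By the pigeonhole principle there is an integer vector $b\ne0$ with $\sum b_in_i=0$ and $H\le\lceil(kj)^{1/(k-1)}\rceil$. Then $j|\mathcal L|/\theta_l\le kH\eta$, and so

$$\eta\ge C^{-1}jH^{-\tau}\ge C^{-1}j^{1-\tau/(k-1)} .$$

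This is (3.2) with $\gamma=\tau/(k-1)-1$. The first claim follows because $\tau\to k+1$ as $N\to\infty$. For $k=2$ we have $9\overline R=\sqrt{768}$ and can take $\underline R=3$. Then $\tau\le6$ is equivalent to $\frac94(N+4)^3\le(N^2/768)^3$, which holds for $N\ge1021$. □

The next lemma says that a smooth function with several approximate periods is nearly constant. It is a small divisor estimate of the kind used for commuting circle maps (see Moser [16]).

**Lemma 1.** *Let $l\ge l_0$, and let $A$ be a compact interval of length at least $2\theta_l$. For $u\in H^s(A)$ put*

$$\eta(u)^2=\sum_{i=0}^{k-1}\int_{A\cap(A-\theta_{l+i})}\big(u(y+\theta_{l+i})-u(y)\big)^2dy .$$

*Then, for all $T\ge1$,*

$$\sup_A|u'|\le C\big(T^{\gamma+3/2}\eta(u)+T^{3/2-s}\|u\|_{H^s(A)}\big).$$

**Proof.** Write $\theta=\theta_l$. Choose a smooth $\chi$ supported in $A$ with $\sum_j\chi(y+j\theta)=1$, and set $\tilde u(y)=\sum_j(\chi u)(y+j\theta)$. This function has period $\theta$, and its $H^s$ norm on $A$ is at most $C\|u\|_{H^s}$. For $y\in A$,

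$$\tilde u(y)-u(y)=\sum_j\chi(y+j\theta)\big(u(y+j\theta)-u(y)\big).$$

Telescoping gives $\|\tilde u-u\|_{L^2(A)}\le C\eta(u)$. By the Gagliardo–Nirenberg inequality, $(\tilde u-u)'$ satisfies the asserted bound.

Each set $A\cap(A-\theta_{l+i})$ contains a full period. So $\tilde u(\cdot+\theta_{l+i})-\tilde u$ has $L^2$ norm at most $C\eta(u)$ over a period. Let $\hat u_j$ be the Fourier coefficients of $\tilde u$. Parseval's identity and (3.2) give $\sum_{j\ne0}|j|^{-2\gamma}|\hat u_j|^2\le C\eta(u)^2$. The bound for $\tilde u'$ follows by splitting $\sum|j||\hat u_j|$ at $|j|=T$ and applying the Cauchy–Schwarz inequality to both parts. □

**Proof of Theorem 3.** It suffices to work on one event $\Omega(I,l,\varepsilon)$. For $f\in\mathcal S$ put

$$\rho(f)=\sup_I|f'|=\sup_{[0,1]}|f'|,\qquad Q_n(f)=h\sum_{(m,l')\in\mathcal A}D_{m,l'}(f)^2+\lambda\|f\|^2 .$$

All $O_p$ terms below are uniform in $f$.

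*Step 1: $Q_n$ controls $\rho$.* Let $A=q(I)$ and $u=f\circ F$. By (B) there is a $t<1$ with $Z_t(l-1)\in[p_1,p_1+\varepsilon)$, and (A) then forces $Z_t(l+1)\le p_2$. So $A$ has length at least $\theta_{l-1}+\theta_l\ge2\theta_l$.

Fix $l'\in\{l,\dots,l+k-1\}$ and put $w(y)=u(y+\theta_{l'})-u(y)$, so that $|w|\le\rho(f)$. Let $A'$ be the set of $y$ with $F(y),F(y+\theta_{l'})\in I_{v_n}$. It fills $A\cap(A-\theta_{l'})$ up to measure $Cv_n$. By (B),

$$\int_{A'}w^2\le C\int_0^1(w^21_{A'})(x_{l'}-X_t)\,dt .$$

Suppose that $t\in(t_{m-1},t_m]$ with $m\ge2$, that $x_{l'}-X_t\in A'$ and that $\delta_{m-1}\le v_n$. Then $(m,l')\in\mathcal A$ and $|D_{m,l'}(f)-w(x_{l'}-X_t)|\le2\rho(f)\delta_m$. The last integral is therefore at most

$$2Q_n(f)+C\rho(f)^2\Big(h+h\sum_m\big(\delta_m^2+1_{\{\delta_m>v_n\}}\big)\Big).$$

By (A.2) we obtain $\eta(u)^2\le CQ_n(f)+O_p(v_n)\rho(f)^2$.

Apply Lemma 1 with $T=\lambda^{-1/(2s+2\gamma)}$. Condition (3.3) says exactly that $T^{2\gamma+3}=n^{1/4-2\varepsilon_0}$ for some $\varepsilon_0>0$. Since $\|u\|_{H^s(A)}\le C\|f\|$,

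$$\rho(f)^2\le Cn^{1/4-2\varepsilon_0}\big(Q_n(f)+O_p(v_n)\rho(f)^2\big).$$

The last term can be absorbed on the left. Outside an event of vanishing probability,

$$\rho(f)^2\le Cn^{1/4-2\varepsilon_0}Q_n(f)\qquad\text{for all }f\in\mathcal S .\tag{A.4}$$

*Step 2: the residuals.* Let $\bar q\in\mathcal S$ be equal to $q-q(p_1)$ on $I$. Its extension has a Lipschitz derivative on $[0,1]$. Put $e_{m,l'}=(D_{m,l'}(\bar q)-\theta_{l'})1_{\{(m,l')\in\mathcal A\}}$. We claim that

$$h\sum_{m,l'}e_{m,l'}D_{m,l'}(f)=O_p(h)\rho(f).\tag{A.5}$$

If $F(x_{l_1}-R)>p_2$, then on $\{\sup X\le R\}$ only indices $l'<l_1$ occur, outside an event of vanishing probability. So it suffices to treat one $l'$, which we drop from the notation.

Write $y_m=Z_{t_{m-1}}(l')$ and $y_m'=Z_{t_{m-1}}(l'+1)$. The event $\{(m,l')\in\mathcal A\}$ belongs to $\mathcal G_{m-1}$. On it, $y_m$ and $y_m'$ lie within $\delta_{m-1}$ of $I$, and

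$$|\bar q(y_m')-\bar q(y_m)-\theta_{l'}|\le C\delta_{m-1}^2 .$$

For small $\delta_{m-1}$ this follows from (2.1) and Taylor's formula, and otherwise the left side is bounded. By (A.1), the differences $\hat p_m(l')-y_m$ and $\hat p_m(l'+1)-y_m'$ have conditional mean and second moment $O(h)$ given $\mathcal G_{m-1}$. Hence

$$|e_m|\le C(\delta_m+\delta_{m-1}),\qquad|E_{m-1}e_m|\le C(h+\delta_{m-1}^2).$$

Moreover, $D_m(f)=\int_0^1f'(z)1_{\{y_m<z\le y_m'\}}dz+O(\rho(f)\delta_m)$. The sum in (A.5) is thus bounded by $\rho(f)$ times

$$Ch\sum_m(h+\delta_m^2)+\int_0^1\Big|h\sum_m(e_m-E_{m-1}e_m)1_{\{y_m<z\le y_m'\}}\Big|\,dz .$$

For each $z$ the inner expression is a sum of martingale differences with variance $O(h^2)$. Both terms therefore have expectation $O(h)$, which proves (A.5).

*Step 3: conclusion.* Let $d=\hat q-\bar q$. The normal equation of (2.2) gives

$$Q_n(d)=-h\sum e_{m,l'}D_{m,l'}(d)-\lambda\langle\bar q,d\rangle\le O_p(h)\rho(d)+C\sqrt{\lambda Q_n(d)} .$$

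Combining this with (A.4),

$$\rho(d)\le O_p(h)\,n^{1/4-2\varepsilon_0}+C\sqrt{\lambda n^{1/4-2\varepsilon_0}}=O_p(n^{-1/4-\varepsilon_0}).\qquad\square$$

**Proof of Theorem 4.** Fix $l$ and $\varepsilon$. We prove a limit theorem on all of $\Omega$ for an idealised statistic. We then compare this statistic with (2.4) on $\Omega(I,l,\varepsilon)$.

*Step 1: one block.* Define the $\mathcal G_{m-2}$-measurable threshold

$$G_m=\begin{cases}x_{\ell_m}&\text{if }Z_{t_{m-2}}(\ell_m)\in I_{\varepsilon/2},\\X_{t_{m-2}}+q(p_*)&\text{otherwise.}\end{cases}$$

For given $m$ write

$$Z_t=F(G_m-X_t),\quad c^Z_t=F'(G_m-X_t)^2c_t,\quad B_i=1_{\{X_{i/n}+U_i<G_m\}},\quad e_i=B_i-Z_{i/n},$$

and form $\hat p_{m-1}$, $\hat p_m$ and $\bar B_m$ from these $B_i$. Put $w_m=\bar q'(\hat p_{m-1})^2$ and

$$\tilde\zeta_m=\frac{w_m}\nu\Big(\bar B_m^2\wedge v_n^2-\frac2K\hat p_m(1-\hat p_m)\Big).$$

Note that $\nu\asymp h\asymp1/K$ and $|\tilde\zeta_m|\le C\log^2n$. Let $Z^c$ be $Z$ without its jumps, and set

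$$\xi_m=\frac1\nu\Big((\bar Z^c_m+\bar e_m)^2-K^{-2}\sum_ie_i^2\Big),$$

where the sum runs over block $m$. Given $\mathcal F_1\vee\mathcal G_{m-1}$, the $e_i$ in this block are independent, centred and bounded. Further,

$$\bar Z^c_m=\int_{t_{m-1}}^{t_m}\varphi_t\Big(\tfrac12F''(G_m-X_t)c_t\,dt-F'(G_m-X_t)\sigma_t\,dW_t\Big),$$

with a deterministic weight $0\le\varphi\le1$ satisfying $\int\varphi^2=\nu$. Freezing the drift at $t_{m-1}$ shows that the product of the two integrals has conditional mean $O(h^2)$. By (A.1) and Burkholder's inequality,

$$E_{m-1}\xi_m=c^Z_{t_{m-1}}+O(h),\qquad E_{m-1}|\xi_m|^p\le C_p\quad\text{for all }p.\tag{A.6}$$

Next, $R_m=\tilde\zeta_m-w_m\xi_m$ satisfies

$$E_{m-1}|R_m|\le C(v_n^{2-r}+h)=o(\sqrt h).\tag{A.7}$$

There are three contributions to check.

- The jumps are handled by $|(x+y)^2\wedge v^2-x^2\wedge v^2|\le2v(|y|\wedge v)$ and $E_{m-1}\sum(|\Delta X|\wedge v_n)\le Chv_n^{1-r}$, the sum running over $(t_{m-1},t_m]$.
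- Removing the truncation from $(\bar Z_m^c+\bar e_m)^2$ costs less than any power of $h$, by the exponential inequalities for continuous martingales and for bounded independent variables.
- With $z=Z_{t_{m-1}}$ we have $\hat p_m(1-\hat p_m)=(2K)^{-1}\sum(e_i+Z_{i/n}-z)^2-(\hat p_m-z)^2$. This differs from $(2K)^{-1}\sum e_i^2$ by $O(h)$ in conditional $L^1$.

Put $\tilde c_m=h^{-1}\int_{t_{m-1}}^{t_m}c_t\,dt$ and decompose

$$\tilde\zeta_m=\tilde c_m+\eta_m+\beta_m+R_m,\qquad\eta_m=w_m(\xi_m-E_{m-1}\xi_m),\quad\beta_m=w_mE_{m-1}\xi_m-\tilde c_m .$$

We have $c_{t_{m-2}}=q'(Z_{t_{m-2}})^2c^Z_{t_{m-2}}$. Since $Z_{t_{m-2}}\in I_{\varepsilon/2}$, the function $\bar q'^2$ has a first order expansion at this point with a uniformly quadratic remainder on $[0,1]$. Given $\mathcal G_{m-2}$, each of $\hat p_{m-1}-Z_{t_{m-2}}$, $c^Z_{t_{m-1}}-c^Z_{t_{m-2}}$ and $\tilde c_m-c_{t_{m-2}}$ has mean and second moment $O(h)$. With (A.6) this gives

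$$|E_{m-2}\beta_m|+E_{m-2}\beta_m^2\le Ch .\tag{A.8}$$

Until Step 4, all quantities in (2.4) are computed from the $\tilde\zeta_m$. The variables $\tilde\zeta_m-\tilde c_m$ are bounded by $C\log^2n$ and have mean $O(\sqrt h)$ given $\mathcal G_{m-2}$. Apply Azuma's inequality to even and odd $m$ separately. It shows that $\hat c_j$ minus the group mean of the $\tilde c_m$ tends to zero in probability, uniformly in $j$. We may therefore assume that $g\in C^3(\mathbb R)$ has compact support.

*Step 2: the martingale part.* Define $\xi_m^*$ like $\xi_m$, with $\bar Z_m^c$ replaced by $-F'(G_m-X_{t_{m-1}})\sigma_{t_{m-1}}\bar W_m$ and $e_i$ replaced by $e_i^*=1_{\{X_{t_{m-1}}+U_i<G_m\}}-Z_{t_{m-1}}$. Put $\eta_m^*=w_m(\xi_m^*-c^Z_{t_{m-1}})$. The first replacement is $O(h)$ in $L^2$, and $E(e_i-e_i^*)^2\le C\sqrt h$. Since all moments are bounded, $\max_mE(\eta_m-\eta_m^*)^2\to0$. A direct calculation gives

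$$E_{m-1}\eta_m^{*2}=2w_m^2\Big(c^Z_{t_{m-1}}+\frac2{K\nu}Z_{t_{m-1}}(1-Z_{t_{m-1}})\Big)^2+O(h),$$

and $2/(K\nu)\to3/\kappa^2$.

Redefine $z_t$ as $p_*$ when no $Z_t(l')$ lies in $I_{\varepsilon/2}$. This changes nothing on $\Omega(I,l,\varepsilon)$. A tie within $I$ in the definition of $z_t$, or a value $Z_t(l')$ on the boundary of $I_{\varepsilon/2}$, occurs for only countably many values of $X_t$. By the occupation formula, $X$ spends no time at these values. Hence for almost every $t$, with $m=m(t)$, we have $F(G_m-X_{t_{m-1}})\to z_t$ in probability.

Let $\tau_j$ be the starting time of group $j$. Set $\chi_m=\sqrt h\,g'(c_{\tau_j})\eta_m$ for $m$ in group $j$, and $\chi_m=0$ for unused blocks. By dominated convergence,

$$\sum_mE_{m-1}\chi_m^2\xrightarrow{P}\frac{\Sigma(g)}{2\kappa},\qquad E_{m-1}\chi_m^4\le Ch^2 .\tag{A.9}$$

Next, every square integrable $(\mathcal F_t)$-martingale $N$, with increments $\Delta_mN=N_{t_m}-N_{t_{m-1}}$, satisfies

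$$\sqrt h\sum_mE\big|E_{m-1}[\eta_m\Delta_mN]\big|\to0 .\tag{A.10}$$

Indeed, by the Cauchy–Schwarz inequality we may replace $\eta_m$ by $\eta_m^*$, and it suffices to treat an $L^2$-dense set of martingales. So take $N=\int H\,dW+N^\perp$, with $H$ bounded and elementary and $N^\perp$ orthogonal to $W$. Integrating out the noise in block $m$ turns $\eta_m^*$ into $w_mc^Z_{t_{m-1}}(\bar W_m^2/\nu-1)$. This is a stochastic integral with respect to $W$, and it is even in the increments of $W$. Hence all terms vanish, except for the finitely many blocks in which $H$ changes. These contribute $O(\sqrt h)$.

Stable convergence now follows by the argument behind Theorem IX.7.28 of Jacod and Shiryaev [11]. We include it because our filtration depends on $n$. Fix $y\in\mathbb R$, and put $\psi_m=E_{m-1}e^{iy\chi_m}$ and $\mathcal E_m=\prod_{m'\le m}e^{iy\chi_{m'}}/\psi_{m'}$. By (A.9), $\mathcal E$ is a uniformly bounded martingale for large $n$, and $\prod_m\psi_m\to\exp(-y^2\Sigma(g)/(4\kappa))$ in probability. For a bounded $\mathcal F_1$-measurable $H$ and $N_t=E[H\mid\mathcal F_t]$,

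$$E[H\mathcal E_M]-EH=\sum_mE\big[\mathcal E_{m-1}\psi_m^{-1}(e^{iy\chi_m}-1)\Delta_mN\big].$$

The right side tends to zero, by (A.10) and because $\sum_mE[\chi_m^2|\Delta_mN|]\le C\sqrt h$. Applying this to $H\exp(-y^2\Sigma(g)/(4\kappa))$ and using $\sqrt n\,h\to2\kappa$, we obtain

$$n^{1/4}\sqrt h\sum_m\chi_m\xrightarrow{\mathcal D_{st}}\sqrt{\Sigma(g)}\,\mathcal N .\tag{A.11}$$

*Step 3: the functional.* Let $\eta_{[j]}$ be the mean of the $\eta_m$ in group $j$, and put $\Delta_j=(Lh)^{-1}\int_{\tau_j}^{\tau_j+Lh}(c_t-c_{\tau_j})\,dt$. By (A.7) and (A.8),

$$\hat c_j=c_{\tau_j}+\Delta_j+\eta_{[j]}+o(\sqrt h)\quad\text{in }L^1,\text{ uniformly in }j .$$

The bounds $E\Delta_j^2\le CLh$ and $E|\eta_{[j]}|^3\le CL^{-3/2}$ are both $o(\sqrt h)$. Taylor's formula therefore gives, in the same sense,

$$g(\hat c_j)-\frac1{Lh}\int_{\tau_j}^{\tau_j+Lh}g(c_t)\,dt=g'(c_{\tau_j})\eta_{[j]}+g''(c_{\tau_j})\big(\tfrac12\eta_{[j]}^2+\Delta_j\eta_{[j]}\big)+o(\sqrt h).\tag{A.12}$$

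We first treat $\eta_{[j]}^2$. Interpolating between (A.7) and $\|R_m\|_4\le C\log^2n$ gives $\|R_m\|_2\le Cn^{-1/13}$. Hence $\|\tilde\zeta_m-c_{\tau_j}-\eta_m\|_2$ and $\|\hat c_j-c_{\tau_j}\|_2$ are at most $Cn^{-1/13}$. For a bounded Lipschitz function $\varphi$ it follows that

$$E\Big|\varphi(\hat c_j)\hat s_j-\varphi(c_{\tau_j})L^{-1}\sum\eta_m^2\Big|\le Cn^{-1/13}=o(L\sqrt h),\tag{A.13}$$

where the sum runs over group $j$. With $\varphi=g'^2$, this and (A.9) give $\Sigma_n(g)\to\Sigma(g)$. With $\varphi=g''$, it shows that the correction in (2.4) replaces $\eta_{[j]}^2$ in (A.12) by $\eta_{[j]}^2-L^{-2}\sum\eta_m^2$. These variables are martingale differences in $j$. Their contribution to $V_n(g)$ has variance $O(h/L)=o(h)$.

We now treat $\Delta_j\eta_{[j]}$. After centring at the start of the group, its contribution has variance at most $CLh\max_jE[\Delta_j^2\eta_{[j]}^2]\le Ch\sqrt{Lh}=o(h)$. For the conditional means, let $N$ be the martingale part of $c$. Then $\Delta_j=\sum\varpi_m\Delta_mN$ with deterministic weights $\varpi_m\in[0,1]$, up to an $L^2$ error $O(Lh+\sqrt{h/L})$. The conditional means thus contribute at most

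$$Ch\sum_mE\big|E_{m-1}[\eta_m\Delta_mN]\big|+o(\sqrt h)$$

in $L^1$, which is $o(\sqrt h)$ by (A.10).

The part of $[0,1]$ not covered by the groups has length $O(Lh)=o(\sqrt h)$. We conclude that $V_n(g)-V(g)=\sqrt h\sum_m\chi_m+o_p(\sqrt h)$, and (A.11) gives (3.4) for the idealised statistic.

*Step 4: the actual statistic.* On $\Omega(I,l,\varepsilon)$, condition (A) implies $G_m=x_{\ell_m}$ whenever $\delta_{m-2}\le\varepsilon/4$. By (A.2) there are only $O_p(1)$ exceptional indices. By Theorem 3, $|\zeta_m-\tilde\zeta_m|$ is $O_p(\log^2n)$ at these indices and $O_p(n^{-1/4-\varepsilon_0}\log^2n)$ uniformly at all others. Hence the $\hat c_j$ change by $o_p(1)$ uniformly, and $h\sum_m|\zeta_m-\tilde\zeta_m|=o_p(n^{-1/4-\varepsilon_0/2})$.

For arguments bounded by $C\log^2n$, the partial derivatives of $V_n(g)$ and $\Sigma_n(g)$ with respect to $\zeta_m$ are at most $Ch\log^4n$. Both statistics therefore change by $o_p(n^{-1/4})$. □

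**Proof of Theorem 5.** We first show that almost surely one of the enumerated events $\Omega(I,l,\varepsilon)$ occurs. The jumps of $X$ are summable, so its local time has a version that is right-continuous in space (see Protter [18], Theorem IV.75). This local time integrates to $IV>0$. Hence the occupation density of $X$ is bounded below on some random interval $[y,y+4\eta]$.

Since $F<1$, we can choose a rational window with $\eta<q(p_2)-q(p_1)<2\eta$ and $q(p_1)$ arbitrarily large. Take it so large that every $l'$ with $x_{l'+1}\ge q(p_1)+\inf X$ satisfies $l'\ge l_0$ and $\theta_{l'}<\eta/(k+4)$. Then (A) holds for small $\varepsilon$. Let $l-1$ be the first index with $x_{l-1}\ge y+q(p_2)$. Then $x_{l'}-q(I)\subset[y,y+4\eta]$ for $l-1\le l'\le l+k-1$, so (B) also holds for small $\varepsilon$.

Next we show that the indicator of accepting a fixed triple converges in probability to the indicator of $\Omega(I,l,\varepsilon)$. By (A.2), the left sides of (3.5) and (3.6) differ from the corresponding time integrals of $Z_t$ by $O_p(b_n^{-2}\sqrt h)=o_p(b_n)$, uniformly in $z$. By right-continuity, the integral corresponding to (3.5) vanishes exactly when (A) holds. The integral corresponding to (3.6) is a local average of the occupation density within $I$. Under (B) it is at least $\varepsilon$. If (B) fails, it converges to a value below $\varepsilon$ at some interior Lebesgue point.

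So with probability tending to one, the first accepted triple is the first triple whose event occurs. Let $I_*$ be its window. It takes countably many values and $\{I_*=I\}\subset\Omega(I)$. Theorem 4 applies on each of these events, which proves the claim. □

**Proof of Theorem 6.** (i) The event $\{Y_i\le\alpha l\}$ equals $\{X_{i/n}<\alpha l+\alpha/2-U_i\}$. Applying $\phi$ to both sides turns it into $\{\phi(X_{i/n})<\alpha l+\alpha/2-U_i^\phi\}$. So the observations coincide. Inequality (4.2) follows from

$$IV(\phi_1)+IV(\phi_{-1})-2IV(\phi_0)=2\varepsilon^2\int_0^1\cos^2(2\pi X_t/\alpha)c_t\,dt ,$$

and the integral is positive by the occupation formula.

(ii) Let $\mathsf L^x$ be the continuous local time of $X$ at time one, and put $\Lambda(u)=\alpha\sum_{j\in\mathbb Z}\mathsf L^{\alpha(u+j)}$. For bounded $\varphi$ of period one,

$$\int_0^1\varphi(X_t/\alpha)c_t\,dt=\int_0^1\varphi(u)\Lambda(u)\,du .\tag{A.14}$$

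If $\int_0^1\varphi=1$, the Cauchy–Schwarz inequality gives $\int\varphi^2\Lambda\ge(\int1/\Lambda)^{-1}$. This bound is approached by normalised smooth positive approximations of $1/(\Lambda+\eta)$ as $\eta\to0$. Hence

$$\underline{IV}=\Big(\int_0^1\frac{du}{\Lambda(u)}\Big)^{-1},\tag{A.15}$$

and the infimum is unchanged if $\phi'$ ranges over all periodic Lipschitz functions with mean one.

Now let $Z=\mu(X)$, $c^Z=\mu'(X)^2c$ and $\xi_m=\nu^{-1}(\bar Y_m^2-2\hat v_m/K)$. The function $\mu(x)-x$ is periodic, and the errors $Y_i-Z_{i/n}$ are conditionally independent and centred, with bounded fourth moments. As in Step 1 of the proof of Theorem 4,

$$E_{m-1}\xi_m=c^Z_{t_{m-1}}+O(\sqrt h),\qquad E\xi_m^2\le C .$$

Consequently,

$$h\sum_m\varphi(\hat Y_{m-1})\xi_m=\int_0^1\varphi(Z_t)c^Z_t\,dt+O_p(\sqrt h),$$

uniformly over $\alpha$-periodic $\varphi$ whose supremum and Lipschitz constant are at most one. For the conditional means this follows from $E|\hat Y_{m-1}-Z_t|\le C\sqrt h$ on $(t_{m-1},t_m]$. For the martingale part, write $\varphi(z)=\varphi(0)+\int_0^\alpha\varphi'(y)1_{\{y<z\bmod\alpha\}}dy$ and argue as for (A.5).

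It follows that

$$\underline{IV}_n=\inf_\psi\int_0^1\big(\psi(\mu(X_t))\mu'(X_t)\big)^2c_t\,dt+O_p(\sqrt h\log^2n).$$

The map $\psi\mapsto(\psi\circ\mu)\mu'$ is a bijection of the periodic Lipschitz functions with mean one. So the infimum decreases to $\underline{IV}$ as $n\to\infty$. □

**Proof of Theorem 7.** Let $\{x\}$ denote the fractional part. The Itô–Tanaka formula for $\alpha^2\{x/\alpha-u\}(1-\{x/\alpha-u\})$ gives, uniformly in $u$,

$$R_\alpha(u):=\frac{\Lambda(u)-IV}\alpha=N_\alpha(u)+O(\alpha),\qquad N_\alpha(u)=\int_0^1\big(2\{X_t/\alpha-u\}-1\big)\,dX_t .$$

In particular $\Lambda(u)-IV=O(\alpha)$ in every $L^p$, and the same holds with time one replaced by $t$. For $0\le u<u'\le1$, Burkholder's inequality and (A.14) give

$$E|N_\alpha(u')-N_\alpha(u)|^4\le CE\Big((u'-u)^2+\int_u^{u'}\Lambda\Big)^2\le C(u'-u)^2 .$$

So $N_\alpha$ is tight in $C[0,1]$.

By (A.14), $\int_0^t\varphi(X_v/\alpha)c_v\,dv\to\int_0^1\varphi\cdot\int_0^tc_v\,dv$ in probability for bounded periodic $\varphi$. This identifies the limits of the brackets of the stochastic integrals $N_\alpha(u)$. Their brackets with $W$ tend to zero, as one sees by approximating $1/\sigma$ with step functions. Their brackets with martingales orthogonal to $W$ vanish. By Theorem IX.7.3 of [11], $R_\alpha$ converges stably in $C[0,1]$ to $\sqrt{IV}\,G$. Here $G$ is a centred Gaussian process, independent of $\mathcal F_1$, with covariance

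$$\int_0^1(2\{v-u\}-1)(2\{v-u'\}-1)\,dv=\sum_{j\ge1}\frac{2\cos(2\pi j(u-u'))}{\pi^2j^2}.$$

Finally, $\int_0^1R_\alpha=0$ by (A.14). Expanding (A.15) gives

$$IV-\underline{IV}=\frac{\alpha^2}{IV}\int_0^1R_\alpha(u)^2du+O_p(\alpha^3).$$

The Fourier expansion of $G$ shows that $\int_0^1G^2$ has the stated law. □
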